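# BERNOULLI ACTIONS OF FINITE ENTROPY OVER LOCALLY COMPACT GROUPS

Claude

*Autonomous unpublished manuscript*

We construct Bernoulli actions of finite entropy for every unimodular, locally compact Polish group with noncompact identity component, amenable or not. They form a canonical one-parameter family whose member of infinite entropy is the Poisson system, and each member restricts to a Bernoulli shift on every lattice. In particular, every Bernoulli shift over a lattice in such a group extends to an action of the whole group. This generalizes Ornstein's theorem that Bernoulli shifts embed in flows.

We further prove Sinai's factor theorem for these groups. As a corollary, every free ergodic action of infinite entropy factors onto the Poisson system.

**1. Introduction.** Let $G$ be a noncompact, locally compact Polish group with Haar measure $\lambda$ and identity component $G^0$. A *system* is a measure-preserving Borel action of $G$ on a standard probability space. It is *free* if almost every stabilizer is trivial. The *Poisson system* $\mathbb X_\alpha$ is the action of $G$ on the Poisson point process of intensity $\alpha$ on $G$. For a countable group $\Gamma$ and a standard probability space $K$, the *Bernoulli shift* is the action of $\Gamma$ on $K^\Gamma$. Its *base entropy* is the Shannon entropy $H(K)$, which is infinite unless $K$ is atomic.

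Wilkens proved that all Poisson systems over a nondiscrete $G$ are isomorphic [23]. They play the part of the Bernoulli shift of infinite entropy. We construct the counterparts of all the other Bernoulli shifts.

THEOREM 1.1. *Let $\Gamma$ be a lattice in $G$. Suppose $G^0$ is noncompact, or $\Gamma\cap G^0$ is trivial. Then every Bernoulli shift over $\Gamma$ is isomorphic to the restriction to $\Gamma$ of a $G$-system.*

For example, fair coin tosses indexed by $\mathrm{SL}(n,\mathbb Z)$ carry a measure-preserving action of $\mathrm{SL}(n,\mathbb R)$ which extends the shift. The hypothesis holds whenever $\Gamma$ has no nontrivial finite normal subgroup.

One action serves for all lattices at once, and it makes sense when $G$ has no lattice. Let $G$ be unimodular and $Y$ a free ergodic system. Choose an equivariant point set $\Pi(y)\subset G$ of intensity $\rho\in(0,\infty)$, and label its points independently from $K$. Up to isomorphism over $Y$, the resulting extension of $Y$ depends only on $t=\rho H(K)$ (Lemma 2.2). We denote it by $Y[t]$. We say a system $V$ is *Bernoulli of entropy $t$* if
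$$Y\times V\cong Y[t]\quad\text{over $Y$, for every free ergodic system }Y.$$
Bernoulli shifts have this property when $G$ is discrete, and Poisson systems have it with $t=\infty$ when $G$ is nondiscrete.

THEOREM 1.2. *Let $G$ be unimodular with $G^0$ noncompact. For each $t\in(0,\infty]$ there is a free, mixing Bernoulli system $\mathbb B_t$ of entropy $t$, and the following hold.*

1. *A finite or countable product of at least two Bernoulli systems of entropies $t_i>0$, one of which is free, is isomorphic to $\mathbb B_{\sum t_i}$.*
2. *Up to isomorphism, $(\mathbb B_t)$ is the only family of free Bernoulli systems, indexed by entropy, such that $\mathbb B_s\times\mathbb B_t\cong\mathbb B_{s+t}$.*
3. *$\mathbb B_\infty$ is isomorphic to the Poisson system.*
4. *The restriction of $\mathbb B_t$ to any lattice $\Gamma$ is a Bernoulli shift of base entropy $t\operatorname{covol}(\Gamma)$.*

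Thus the Poisson system is a countable product of Bernoulli systems of finite entropy. If $G$ has a sofic lattice, as every connected linear semisimple Lie group does, then the $\mathbb B_t$ are pairwise nonisomorphic by (4) and [4, 13].

For an ergodic system $X$, let $h(X)$ be the supremum, over free $Y$ with $Y\times X$ ergodic, of the Rokhlin entropy of $Y\times X$ relative to $Y$, per unit of Haar measure. Section 6 gives the details.

THEOREM 1.3. *Let $G$ be unimodular with $G^0$ noncompact. A free ergodic system $X$ factors onto $\mathbb B_t$ whenever $0<t\le h(X)$. In particular, if $h(X)=\infty$, then $X$ factors onto the Poisson system.*

1.1. *Earlier work.* Ornstein classified Bernoulli shifts over $\mathbb Z$ [16], embedded them in flows, and classified those flows [17]. Feldman treated $\mathbb R^n$ [8], and Ornstein and Weiss treated a large class of amenable groups [18]. For arbitrary countably infinite groups, Bowen [5] and Seward [20] proved that shifts of equal base entropy are isomorphic, and Seward proved Sinai's factor theorem [19].

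For nonamenable locally compact groups, the closest result is that of Wilkens. Bowen asked whether a locally compact sofic group has a class of actions resembling Bernoulli shifts, with one member for each value of entropy and with completely positive entropy ([6], Section 8). Liu proved that Poisson systems have completely positive sofic entropy [15], so the same is true of their factors $\mathbb B_t$. Theorem 1.2 supplies a class of the kind Bowen describes. We identify its parameter through lattices and cross sections, and do not compute the sofic entropy of [6].

We borrow several ideas. Lemma 2.2 is a variant of the isomorphism theorem for Bernoulli extensions in [7]. Changing one factor of a product while the other is held fixed is Bowen's device from [5]. The process in Section 3 is an iterated cluster process (compare [10]), and Poisson suspensions of finite entropy over $\mathbb Z$ are studied in [9]. Lemma 6.2 is an analogue of a theorem of Seward and Tucker-Drob [21], and its last step uses the random labeling of Abért and Weiss [2].

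1.2. *Paper outline.* Section 2 contains the formal properties of Bernoulli systems. The main difficulty is that the exact position of a single Poisson point already carries infinite entropy. In Section 3 we define a process $Z$ whose points are the leaves of infinite trees. The fine digits of a position are stored at remote ancestors, and these are very sparse.

Section 4 is the core of the paper. We find a copy of $Z$ inside a Bernoulli extension of finite entropy, remove it, and fill the holes with spare randomness. What remains is again a Bernoulli extension, it is independent of the copy, and the operation is invertible. We deduce Theorems 1.1 and 1.2 in Section 5 and prove Theorem 1.3 in Section 6.

**2. Bernoulli systems over groups.** From now on $G$ is unimodular, as is any group with a lattice. We discard invariant null sets freely and take maps to be strictly equivariant ([24], Appendix B).

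A *site space* over a free system $Y$ is a standard Borel $G$-space $S$ with two equivariant Borel maps: a map $S\to Y$ with countable fibers $S_y$, and a location map $S\to G$. For an invariant function $f\ge0$ on $S$, set
$$\langle f\rangle:=\mathbb E\sum_{s\in S_y\text{ located in }A}f(s),\qquad\text{where }\lambda(A)=1 .$$
The *density* of an invariant set of sites is $\langle\cdot\rangle$ of its indicator. We use the same notation when $f$ depends on further invariant randomness.

Unimodularity gives the mass transport principle: if mass is sent invariantly between sites, or between sites and points of $G/N$ for a compact subgroup $N$, then the densities of mass sent and received agree (see [1]). Here $G/N$ carries the image of $\lambda$. In particular, densities do not depend on the location map.

REMARK 2.1 (Cross sections). By [14], Theorem 4.2 and Proposition 4.3, a free system $Y$ has a Borel subset $Y_0$ such that $\Pi(y)=\{g:g^{-1}y\in Y_0\}$ is uniformly discrete and $\Pi(y)F=G$ for a fixed compact set $F$. The orbit relation on $Y_0$ has countably infinite classes and preserves a finite measure. It is ergodic if $Y$ is.

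Moving sites to nearby points of $\Pi(y)$ identifies $S/G$ with a Borel subset of $Y_0\times\mathbb N$, and density with measure. In the same way, equivariant countable subsets of $G/N$ are site spaces. There is an invariant Borel map $S\to[0,1]$ which is injective on each fiber, and we use it to order sites. If $Y$ is ergodic and $S$ has finite positive density, then standard facts about ergodic equivalence relations [11] give the following.

1. $S$ splits into countably many invariant parts of any prescribed densities with the correct sum.
2. $S$ is in equivariant bijection over $Y$ with any site space of the same density.
3. There is an equivariant permutation of $S$ which preserves each fiber and has only infinite orbits.

A *Bernoulli extension* of a free ergodic $Y$ is given by countably many site spaces $S_i$ of finite densities $\rho_i$, together with probability spaces $K_i$. Given $y$, all sites receive independent labels, those in $S_i$ from $K_i$. The *entropy* of the extension is $\sum_i\rho_iH(K_i)$.

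LEMMA 2.2 (Relative isomorphism). *Bernoulli extensions of $Y$ of equal entropy are isomorphic over $Y$.*

PROOF. Discard terms with $\rho_iH(K_i)=0$. We may replace $K_i$ by any space of the same entropy, finite or infinite, by applying Ornstein's isomorphism [16] along the orbits in Remark 2.1(3). Replace it by a countable product of spaces whose entropies are integer powers of $2$, and put each factor on its own copy of $S_i$. So we may assume every $H(K_i)$ is an integer power of $2$, in both extensions.

For each extension, lay intervals of lengths $\rho_iH(K_i)$ end to end. By passing to the common refinement and using Remark 2.1(1), we reduce to two single terms with $\rho H(K)=\rho'H(K')$ and $H(K)=2^jH(K')$, $j\ge0$. Replace $K$ by $(K')^{2^j}$. The first extension is now a $K'$-labeling of $2^j$ copies of $S$, which have total density $\rho'$. Apply Remark 2.1(2). □

The system $Y[t]$ is free, and it is ergodic by the usual zero-one law. Site spaces pull back to extensions without change of density. Hence, for any ergodic extension $X\to Y$,
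$$X\times_YY[t]\cong X[t]\ \text{ over }X,\qquad Y[s][t]\cong Y[s]\times_YY[t]\cong Y[s+t]\ \text{ over }Y.\tag{2.1}$$
The same holds for countable fiber products. So a countable product of Bernoulli systems is Bernoulli, and entropies add. Bernoulli systems are ergodic, being factors of $Y[t]$.

There are two immediate examples. If $U$ is a compact open subgroup, then $K^{G/U}$ is Bernoulli of entropy $H(K)/\lambda(U)$, because $Y\times G/U$ is a site space. If $G$ is nondiscrete, then $\mathbb X_\alpha$ is Bernoulli of infinite entropy. Indeed, cut the Voronoi cells of $\Pi(y)$ equivariantly into pieces whose measures are powers of $2$, and identify each piece measurably with an interval. The restrictions of the process to the pieces are independent labels with countably many laws, each of infinite entropy. The Poisson system is also free and mixing [1].

PROPOSITION 2.3 (Restriction to a lattice). *Let $V_1,V_2$ be Bernoulli of entropies $t_1,t_2>0$, and let $\Gamma$ be a lattice acting freely on $V_1$. Then the restriction of $V_1\times V_2$ to $\Gamma$ is a Bernoulli shift of base entropy $(t_1+t_2)\operatorname{covol}(\Gamma)$.*

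PROOF. Choose $K_i$ with $H(K_i)=t_i\operatorname{covol}(\Gamma)$. Let $X$ be a free ergodic $\Gamma$-system, and let $Y=(G\times X)/\Gamma$ be the induced $G$-system, which is free and ergodic. The system induced from $X\times V_i$ is $Y\times V_i$. The system induced from $X\times K_i^\Gamma$ is $Y[t_i]$, with a coset of $\Gamma$ as the set of sites.

These are isomorphic over $Y$, and hence over $G/\Gamma$. Restricting to the fibers above the trivial coset gives $X\times V_i\cong X\times K_i^\Gamma$ as $\Gamma$-systems. Taking $X=K_2^\Gamma$ gives $V_1\times K_2^\Gamma\cong (K_1\times K_2)^\Gamma$. In particular, $V_1$ is $\Gamma$-ergodic. Taking $X=V_1$ then gives $V_1\times V_2\cong V_1\times K_2^\Gamma$. □

**3. Cells and trees.** Assume $G^0$ is noncompact. By the Gleason–Yamabe theorem [22], each neighborhood of $e$ contains a compact subgroup $N$ which is normal in an open subgroup $G'$, such that $L:=G'/N$ is a connected Lie group. Fix such an $N$. Since $G^0\subseteq G'$, the group $L$ is noncompact. Set $k:=\dim L$ and $M:=G/N$. When $G$ is a connected Lie group, one may take $M=L=G$.

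The group $G$ acts on $M$ on the left, and $L$ acts freely on the right. Both preserve $\lambda$. A left-invariant Riemannian metric on $L$ gives a $G$-invariant distance on $M$, infinite between different $L$-orbits. We write $B(x,r)$ for closed balls. Right multiplication by $d\in L$ is $\|\mathrm{Ad}\,d^{-1}\|$-Lipschitz. The letter $C$ denotes constants depending only on these data and on the element $u$ below.

LEMMA 3.1 (An element with slow distortion). *There is $u\in L$ such that $\operatorname{dist}(e,u^j)\ge1$ and $\|\mathrm{Ad}\,u^j\|\le C|j|^{k-1}$ for all $j\neq0$.*

PROOF. It suffices to find $u$ with $\mathrm{Ad}\,u$ unipotent and $u^j\to\infty$, and then pass to a power. If $\mathrm{ad}\,v$ is nilpotent and nonzero for some $v$ in the Lie algebra $\mathfrak l$, take $u=\exp v$.

Otherwise the nilradical is central. The nilradical contains $[\mathfrak l,\mathfrak r]$, where $\mathfrak r$ is the radical. So $(\mathrm{ad}\,v)^2=0$ for $v\in\mathfrak r$, and $\mathfrak r$ is central too. A Levi factor has no nonzero nilpotent elements, so it is compact. Thus $L$ is the product of a compact subgroup and its connected center. The latter is noncompact, so it contains a closed copy of $\mathbb Z$. □

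LEMMA 3.2 (Small cells). *For every sufficiently small $\delta>0$ and every free system $Y$, there is an equivariant partition of $M$ into cells $Q$, indexed by a site space over $Y$, with the following properties.*

1. *The cells have $\delta/2$-separated centers $c(Q)$, with $Q\subseteq B(c(Q),\delta)$.*
2. *The density of cells is at most $C\delta^{-k}$, and $\langle\lambda(Q)\rangle=1$.*
3. *For $x\in M$ and $\eta\le\delta$, the ball $B(x,\eta)$ meets two cells with probability at most $C\eta/\delta$.*

PROOF. For a suitable finite set $F\subset G$, the image of $\Pi(y)F$ is $\delta/2$-dense in $M$. Locally finite Borel graphs have Borel maximal independent sets [12], so we may equivariantly choose a maximal $\delta/2$-separated subset of this image. Take its points as centers, and assign each $x\in M$ to the first center within distance $\delta$.

Open balls of radius $\delta/4$ around the centers are disjoint, so mass transport gives (2). If $B(x,\eta)$ meets two cells, then some center $c$ has $|\operatorname{dist}(x,c)-\delta|\le\eta$. The expected number of such centers is at most $C\delta^{-k}\cdot\eta\delta^{k-1}$. □

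Let $a:=2k+1$ and $b:=ak+6$. Take a large integer $q_0$, set $q_{n+1}:=q_n^b$, and define
$$\alpha_n:=q_n^{-1},\qquad\sigma_n:=q_{n+1},\qquad\theta_n:=\alpha_n/\sigma_n,\qquad\delta_n:=q_n^{-a},\qquad\varepsilon_n:=q_n^{-3},$$
$$D_n:=\{u^j:1\le j\le q_{n+1}^2\}.$$
Since $q_0\cdots q_m\le q_m^{b/(b-1)}$, we have
$$\alpha_{n+1}|D_n|=\sigma_n,\qquad\prod_{n<m}|D_n|\le q_m^3.\tag{3.1}$$
Right multiplication by $d_n\in D_n$ is $q_{n+1}^{2k-1}$-Lipschitz. Hence right multiplication by a product $d_{m-1}\cdots d_n$, with $d_j\in D_j$, is $q_m^{2k}$-Lipschitz. So for $r>0$,
$$\operatorname{dist}(x,x')\le r\delta_m\quad\Longrightarrow\quad\operatorname{dist}(xd_{m-1}\cdots d_n,\;x'd_{m-1}\cdots d_n)\le r/q_m.\tag{3.2}$$

We define finite sets $\mathcal T_n$ of *trees of level $n$*, with laws $\tau_n$. The set $\mathcal T_0$ is a single point, and
$$\mathcal T_{n+1}:=(\mathcal T_n\sqcup\{\varnothing\})^{D_n},\qquad\tau_{n+1}:=\pi_n^{D_n},$$
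where $\pi_n$ gives $\varnothing$ with probability $1-\theta_n$ and a sample from $\tau_n$ otherwise. In words, a vertex of level $n+1$ has a potential child for each $d\in D_n$, present with probability $\theta_n$. Writing $H(\theta)$ for the binary entropy, we have
$$H(\tau_{n+1})=|D_n|H(\pi_n),\qquad H(\pi_n)=H(\theta_n)+\theta_nH(\tau_n).\tag{3.3}$$
Therefore
$$\bar h:=\lim_m\alpha_mH(\tau_m)=\sum_n\sigma_nH(\theta_n)\le C\sum_n\frac{\log q_n}{q_n},$$
which tends to $0$ as $q_0\to\infty$.

Let $\partial$ replace each point $(x,T)\in M\times\mathcal T_{n+1}$ by its children, the points $(xd,T_d)$ with $T_d\neq\varnothing$. This is a vaguely continuous, equivariant map on locally finite counting measures. It carries intensity $\alpha_{n+1}\lambda\times\tau_{n+1}$ to intensity $\alpha_n\lambda\times\tau_n$.

Let $P_m$ be the Poisson process of intensity $\alpha_m\lambda\times\tau_m$. For a continuous, compactly supported $f\ge0$ on $M\times\mathcal T_n$, let $f_m(x,T)$ be the sum of $f$ over the level $n$ descendants of $(x,T)\in M\times\mathcal T_m$. Then
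$$-\log\mathbb E\exp(-P_m(f_m))=\alpha_m\int(1-\exp(-f_m))\,d\lambda\,d\tau_m .$$
This is nonincreasing in $m$, because $1-\exp(-r)$ is subadditive. The processes $\partial^{m-n}P_m$ all have the same intensity, so they are tight, and hence they converge in law as $m\to\infty$. The limits are consistent under $\partial$. They define a $G$-invariant law on sequences $z=(z_n)_{n\ge0}$ with $\partial z_{n+1}=z_n$, characterized by
$$\mathbb E\exp(-z_n(f))=\lim_m\mathbb E\exp(-P_m(f_m)).\tag{3.4}$$
We call this system $Z$.

**4. Finding the trees in a Bernoulli extension.** This section proves the following statement.

PROPOSITION 4.1. *The process $z_0$ has intensity $\alpha_0$. For every free ergodic $Y$ and every $s\ge\bar h$, we have $Y[s]\times Z\cong Y[s+\bar h]$ over $Y$.*

4.1. *Slots and links.* Fix $Y$. The *cells of level $n$* are those of Lemma 3.2 with $\delta=\delta_n$. Their density is at most $Cq_n^{ak}=C\varepsilon_n^2\sigma_n$. Let $E_n$ be the set of $x\in M$ such that $B(x,4/q_{n+1})$ meets two of them. Then
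$$\mathbb P(x\in E_n)\le Cq_n^{a-b}\le C\varepsilon_n.\tag{4.1}$$

Give each level $n$ cell $Q$ an ordered list of $\lfloor\sigma_n\lambda(Q)\rfloor$ *slots*. The density of level $n$ slots lies between $(1-C\varepsilon_n^2)\sigma_n$ and $\sigma_n$. For a slot $s$, write $Q(s)$ for its cell and $c(s)$ for the center of that cell.

Give all slots independent bits $\xi(s)$, of mean $\theta_n$ at level $n$. This defines a Bernoulli extension $X$ of $Y$, of some entropy $h'\le\bar h$. A slot is *occupied* if $\xi(s)=1$. A cell is *active* if exactly one of its slots is occupied.

A *branch* is a pair $(s,d)$, where $s$ is an occupied slot of level $n+1$ and $d\in D_n$. If $Q(s)$ is active, the branch *applies* to the level $n$ cell containing $c(s)d$. Each cell orders its applicants by $(Q(s),d)$ and gives them one slot each, in order, until slots or applicants run out.

A slot given to $(s,d)$ is *linked*, and $s$ is its *parent*. A branch which receives no slot is *loose*. A slot is *anchored* if it has ancestors at all higher levels. Whether a level $n$ slot is linked or anchored depends only on $y$ and the bits of levels greater than $n$.

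Let $r_n$ be the density of occupied anchored slots of level $n$.

LEMMA 4.2 (Most slots are anchored). *At level $n$, unlinked slots have density at most $C\varepsilon_n\sigma_n$, and occupied unanchored slots have density at most $C\varepsilon_n\alpha_n$. Consequently, $(1-C\varepsilon_n)\alpha_n\le r_n\le\alpha_n$.*

PROOF. Let $w(Q)$ be the probability, given $y$, that $Q$ is active. At level $n$ we have $0\le\alpha_n\lambda(Q)-w(Q)\le\theta_n+(\alpha_n\lambda(Q))^2$ and $\lambda(Q)\le C\delta_n^k$. Thus
$$\langle\alpha_n\lambda(Q)-w(Q)\rangle\le C\varepsilon_n\alpha_n.\tag{4.2}$$

Let $R(Q)$ be the number of applicants to a level $n$ cell $Q$. It counts the pairs $(Q',d)$ with $Q'$ active of level $n+1$, $d\in D_n$ and $c(Q')d\in Q$. Each $Q'$ occurs at most once, since $D_n$ is $1$-separated. Given $y$, the variable $R(Q)$ is therefore a sum of independent indicators, and its variance is at most its mean $\mu(Q)$. Mass transport gives $\langle\mu\rangle\le|D_n|\alpha_{n+1}=\sigma_n$. By Cauchy–Schwarz,
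$$\langle|R-\mu|\rangle\le\langle\sqrt\mu\rangle\le\langle1\rangle^{1/2}\langle\mu\rangle^{1/2}\le C\varepsilon_n\sigma_n.$$

Fix $d\in D_n$. The sets $Q'd$ partition $M$, and by (3.2) each lies within $1/q_{n+1}$ of $c(Q')d$. Let $Q^d$ be the union of those with $c(Q')d\in Q$. The partitions $(Q^d)$ and $(Q)$ agree outside $E_n$, so (4.1) gives $\langle|\lambda(Q^d)-\lambda(Q)|\rangle\le C\varepsilon_n$. By (4.2) at level $n+1$,
$$\Big\langle\Big|\mu(Q)-\alpha_{n+1}\sum_{d\in D_n}\lambda(Q^d)\Big|\Big\rangle\le C\varepsilon_{n+1}\sigma_n.$$
Together these estimates give $\langle|R(Q)-\sigma_n\lambda(Q)|\rangle\le C\varepsilon_n\sigma_n$. The quantity inside the brackets bounds the number of unlinked slots in $Q$, which proves the first claim.

An unanchored slot of level $n$ equals or descends from an unlinked slot of some level $m\ge n$. Given the bits above level $m$, the expected number of occupied level $n$ slots equal to or descending from a given level $m$ slot is at most
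$$\theta_m\prod_{j=n}^{m-1}\theta_j|D_j|=\alpha_n/\sigma_m.$$
So occupied unanchored slots of level $n$ have density at most $\sum_{m\ge n}C\varepsilon_m\alpha_n\le C\varepsilon_n\alpha_n$. □

Let $s=s_n$ be anchored of level $n$, with ancestors $s_m$, where $s_m$ was given to the branch $(s_{m+1},d_m)$. Its *position* is
$$p(s):=\lim_m c(s_m)d_{m-1}\cdots d_n.$$
Since $c(s_{m+1})d_m\in Q(s_m)$, terms $m$ and $m+1$ are within $1/q_m$ of each other by (3.2). So the limit exists, and
$$p(s)=p(s_{n+1})d_n,\qquad\operatorname{dist}(p(s),c(s_{n+1})d_n)\le2/q_{n+1},\qquad\operatorname{dist}(p(s),c(s))\le2\delta_n.\tag{4.3}$$

LEMMA 4.3 (Most positions lie in their cells). *The occupied anchored slots $s$ of level $n$ with $p(s)\notin Q(s)$ have density at most $C\varepsilon_n\alpha_n$.*

PROOF. For such a slot, put $Q'=Q(s_{n+1})$. Every point of $Q'd_n$ is within $3/q_{n+1}$ of both $p(s)\notin Q(s)$ and $c(Q')d_n\in Q(s)$. Hence $Q'd_n\subseteq E_n$. Given $y$, a pair $(Q',d)$ obtains an occupied slot with probability at most $\alpha_{n+1}\lambda(Q')\theta_n$. The density in question is therefore at most $\alpha_{n+1}\theta_n|D_n|\,\mathbb P(x\in E_n)\le C\varepsilon_n\alpha_n$. □

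4.2. *Removing the trees.* Let $\xi'$ be an independent copy of $\xi$, given $y$. Give each loose branch $(s,d)$, with $s$ of level $n+1$, an independent label of law $\pi_n$. Let $W$ be the system which records

- $y$ and $\xi$;
- the bits $\xi'(s)$ of anchored slots $s$;
- the labels of loose branches $(s,d)$ with $s$ anchored.

The unrecorded variables are used only in proofs.

LEMMA 4.4 (Entropy count). *We have $W\cong Y[h'+\bar h]$ over $Y$.*

PROOF. The system $W$ is a Bernoulli extension of $X$. Let $g_n$ be the density of anchored slots of level $n$, and let $\ell_n$ be the density of loose branches of anchored slots of level $n+1$. Then $g_n+\ell_n=r_{n+1}|D_n|$ and $r_n=\theta_ng_n$. By (3.3),
$$g_nH(\theta_n)+\ell_nH(\pi_n)=r_{n+1}H(\tau_{n+1})-r_nH(\tau_n).$$
Summing over $n$ shows that the extension has entropy $\lim_m r_mH(\tau_m)$, which is $\bar h$ by Lemma 4.2. Apply (2.1). □

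Each occupied slot $s$ of level $n$ has a tree $T(s)\in\mathcal T_n$, defined by induction on $n$. If $(s,d)$ is loose, then $T(s)_d$ is its label. If $(s,d)$ receives the slot $s'$, then $T(s)_d$ is $T(s')$ when $s'$ is occupied, and $\varnothing$ otherwise. Define
$$\zeta(s):=\begin{cases}\xi'(s)&\text{if $s$ is anchored,}\\ \xi(s)&\text{otherwise.}\end{cases}$$
We also need a truncated version. Set $\zeta^m(s):=\xi'(s)$ if $s$ has level at least $m$ or has an ancestor of level $m$, and set $\zeta^m(s):=\xi(s)$ otherwise. For each $s$, we have $\zeta^m(s)=\zeta(s)$ for all large $m$.

LEMMA 4.5 (Independence). *Condition on $y$ and on $\xi$ at all levels at least $m$. Then the trees of the occupied level $m$ slots are independent with law $\tau_m$. The family $\zeta^m$ is independent of these trees, and has the law of $\xi$ given $y$ alone.*

PROOF. Attach to every pair $(s,d)$, loose or not, an array of independent bits which generates a sample of its label law. The array has one bit for each potential vertex, of mean $\theta_j$ for a vertex of level $j$. Call these level $j$ bits, together with the level $j$ values of $\xi$ and $\xi'$, the *sources of level $j$*. They are independent with mean $\theta_j$, and independent of the sources of other levels.

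Reveal the sources for $j=m-1,\ldots,0$ in turn. The sources above level $j$ determine the links at level $j$ and the vertices of level $j+1$ present in our trees. They also determine which source is read by each potential child of those vertices, and which source is read by each $\zeta^m(s)$ of level $j$.

No source is read twice. Indeed, a slot is given to at most one branch, and $\xi(s)$ is read by one of our trees exactly when $s$ has an ancestor of level $m$. In that case $\zeta^m(s)$ reads $\xi'(s)$. So, given all earlier steps, the bits read at step $j$ are independent with mean $\theta_j$. Finally, at levels at least $m$, the family $\zeta^m$ equals $\xi'$, which nothing else reads. □

Let $w_m$ be the counting measure of the points $(p(s),T(s))$, where $s$ ranges over occupied anchored slots of level $m$. By Lemma 4.5, its intensity is $r_m\lambda\times\tau_m$. By (4.3), we have $w_m\le\partial w_{m+1}$. So we may define the increasing limit
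$$z_n:=\lim_m\partial^{m-n}w_m .$$
Since $r_m/\alpha_m\to1$, this process has intensity $\alpha_n\lambda\times\tau_n$. In particular it is locally finite, and $\partial z_{n+1}=z_n$. Both $\zeta$ and $z=(z_n)$ are equivariant functions on $W$.

LEMMA 4.6 (Output law). *The map $(y,\zeta,z)$ is a factor map from $W$ onto $X\times Z$.*

PROOF. Fix $n$ and a compactly supported Lipschitz function $f\ge0$ on $M\times\mathcal T_n$. For $m\ge n$ we couple $w_m$ with $P_m$.

In each level $m$ cell $Q$, couple the binomial number of occupied slots with a Poisson variable of mean $\alpha_m\lambda(Q)$. This can be done with expected absolute difference at most $\sigma_m\lambda(Q)\theta_m^2+\theta_m$. Place the Poisson number of points uniformly in $Q$. Use only $y$, the bits of $\xi$ in $Q$, and fresh randomness independent between cells.

Within each cell, match as many of these points as possible with occupied anchored slots, in order. A matched point takes the tree of its slot, and an unmatched point takes a fresh tree of law $\tau_m$. By Lemma 4.5, the result is a copy of $P_m$ independent of $(y,\zeta^m)$. The coupling is $G$-invariant.

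By Lemma 4.2 and the bound above, unmatched points of $P_m$ and of $w_m$ have density at most $C\varepsilon_m\alpha_m$. Their trees have law $\tau_m$, so their expected contribution to $P_m(f_m)$ and $w_m(f_m)$ is at most $C\varepsilon_m\alpha_n\int f\,d\lambda\,d\tau_n$. Matched points are within $3\delta_m$ of each other, so their corresponding descendants are within $3/q_m$ by (3.2). These descendants have density at most $\alpha_n$. Thus, for a constant $C_f$ independent of $m$,
$$\mathbb E|P_m(f_m)-w_m(f_m)|\le C_f(\varepsilon_m+1/q_m)\longrightarrow0.$$
Also $w_m(f_m)$ increases to $z_n(f)$.

Let $\phi$ be a bounded measurable function on $X$ which, for each $y$, depends on finitely many bits. Then $\phi(y,\zeta^m)\to\phi(y,\zeta)$, and so
$$\mathbb E\big[\phi(y,\zeta)\exp(-z_n(f))\big]=\lim_m\mathbb E\big[\phi(y,\zeta^m)\exp(-P_m(f_m))\big]=\mathbb E\phi(y,\xi)\cdot\lim_m\mathbb E\exp(-P_m(f_m)).$$
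These expectations determine the joint law of $(y,\zeta,z_n)$, and $z_n$ determines $z_0,\ldots,z_{n-1}$. Comparison with (3.4) finishes the proof. □

LEMMA 4.7 (Decoding). *The triple $(y,\zeta,z)$ almost surely determines the point of $W$.*

PROOF. The *state* of a cell records whether it is active; if so, whether its occupied slot is anchored; and if so, the tree of that slot.

Let $Q$ have level $n$. Suppose we know $y$, $\zeta$ and the states of the level $n+1$ cells $Q'$ such that $c(Q')D_n$ meets $Q$. Then we know the applicants to $Q$, the slots they receive, and which slots of $Q$ are anchored. For an anchored slot $s$, the tree of its parent gives $\xi(s)$, and gives $T(s)$ if $s$ is occupied. For any other slot, $\xi(s)=\zeta(s)$. So a fixed rule computes these data for $Q$, and in particular its state. The rule makes sense for arbitrary input states.

Now guess the states at a high level $m$. If $z_m$ has exactly one point in a cell, declare the cell active, with an anchored slot carrying the tree of that point. Declare all other cells inactive. The guess at $Q$ is correct unless one of the following occurs.

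1. $Q$ has an occupied unanchored slot.
2. $Q$ contains a point of $z_m-w_m$.
3. Some occupied anchored level $m$ slot $s$ has $p(s)\notin Q(s)$, and either $Q=Q(s)$ or $p(s)\in Q$.

The process $z_m-w_m$ has density $\alpha_m-r_m$. By Lemmas 4.2 and 4.3, wrong guesses therefore have density at most $C\varepsilon_m\alpha_m=Cq_m^{-4}$.

Run the rule downward from the guess. A wrong state at level $j+1$ affects at most $|D_j|$ cells of level $j$. By (3.1) and mass transport, the cells of a fixed level $n<m$ with wrong output have density at most $Cq_m^{-4}q_m^3=C/q_m$. This is summable in $m$. By Borel–Cantelli, the output at each cell is correct for all large $m$.

We have recovered $\xi$ and the trees of all occupied anchored slots. The loose labels recorded in $W$ are entries of these trees, and $\xi'=\zeta$ on anchored slots. □

PROOF OF PROPOSITION 4.1. The process $z$ above has the law of $Z$, and $z_0$ has intensity $\alpha_0$. Lemmas 4.4, 4.6 and 4.7 give $Y[h']\times Z\cong Y[h'+\bar h]$ over $Y$. Take the fiber product of both sides with $Y[s-h']$. □

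**5. Existence and isomorphisms.** We add independent labels to $Z$. They supply the spare randomness required by Proposition 4.1, and they remove symmetries.

REMARK 5.1 (Breaking symmetry). Let $\Sigma\subset M$ be locally finite with $\Sigma\cap L$ infinite, and fix $v\in\Sigma\cap L$. The stabilizer of $v$ in $G$ is $N$. So if $g\notin N$ preserves $\Sigma$, then $v':=gv\in\Sigma\setminus\{v\}$, and $g(vl)=v'l$ for all $l\in L$. This map on $L$ is injective, has no fixed point, and depends only on $v'$. Hence each of the countably many possible $v'$ specifies infinitely many disjoint pairs in $\Sigma$ whose labels must agree if $g$ is to preserve a labeling. In particular, a nontrivial i.i.d. labeling of $\Sigma$ almost surely has stabilizer contained in $N$.

PROPOSITION 5.2. *If $G^0$ is noncompact, then for each $t\in(0,\infty]$ there is a free Bernoulli system $\mathbb A_t$ of entropy $t$.*

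PROOF. By taking products, we may assume $t<\infty$. Fix $N$ as in Section 3, and choose $q_0$ so that $2\bar h\le t$. Let $\Sigma\subset M$ be the support of $z_0$. It has some intensity $\rho\in(0,\alpha_0]$. Let $V$ be the extension of $Z$ obtained by labeling $\Sigma$ independently from a space $K$ with $\rho H(K)=t-\bar h$.

For any free ergodic $Y$, the system $Y\times Z$ is free, and it is ergodic as a factor of $Y[2\bar h]$. By (2.1) and Proposition 4.1,
$$Y\times V\cong(Y\times Z)[t-\bar h]\cong Y[t-\bar h]\times Z\cong Y[t]$$
over $Y$. So $V$ is Bernoulli of entropy $t$.

Taking $Y=\mathbb X_1$ shows that $Z$ is a factor of an independently marked Poisson process, so $Z$ is mixing. The noncompact subgroup $G'$ therefore acts ergodically, and $\Sigma\cap L$ is almost surely nonempty. It is infinite by Poincaré recurrence. By Remark 5.1, almost every stabilizer in $V$ lies in $N$.

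Finally, choose subgroups $N_j$, $j\ge1$, shrinking to $\{e\}$. Let $\mathbb A_t$ be the product of the corresponding systems $V$ of entropies $2^{-j}t$. □

PROOF OF THEOREM 1.2. Set $\mathbb B_t:=\mathbb A_{t/2}\times\mathbb A_{t/2}$. The definition of a Bernoulli system gives an exchange rule: if $Y$ is free and ergodic, and $V,V'$ are Bernoulli of the same entropy, then $Y\times V\cong Y\times V'$.

For (1), group the factors to obtain $V_1\times V_2$ with $V_1$ free. Let the entropies be $t_1,t_2$, put $t=t_1+t_2$, and take $0<\varepsilon<\min(t_2,t/2)$. Apply the exchange rule first with $Y=V_1$ and then with $Y=\mathbb A_\varepsilon$:
$$V_1\times V_2\cong V_1\times\mathbb A_{t_2-\varepsilon}\times\mathbb A_\varepsilon\cong\mathbb A_{t-\varepsilon}\times\mathbb A_\varepsilon.$$
The same computation applies to $\mathbb B_t$, which proves (1).

By (1), we have $\mathbb B_s\times\mathbb B_t\cong\mathbb B_{s+t}$. Any other family as in (2) satisfies $\mathbb B'_t\cong\mathbb B'_{t/2}\times\mathbb B'_{t/2}\cong\mathbb B_t$, which proves (2). Wilkens proved that $\mathbb X_\alpha\cong\mathbb X_\alpha\times\mathbb X_\alpha$ ([23], Proposition 1.5), so (1) gives (3). Then $\mathbb B_t\times\mathbb B_\infty\cong\mathbb X_\alpha$, so $\mathbb B_t$ is mixing. Proposition 2.3 gives (4). □

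PROOF OF THEOREM 1.1. Bernoulli shifts of equal base entropy over a countably infinite group are isomorphic [20]. So it suffices to realize every positive base entropy. If $G^0$ is noncompact, use Theorem 1.2(4).

Otherwise $G^0$ is compact and $\Gamma\cap G^0=\{e\}$. By van Dantzig's theorem, $G^0$ is the intersection of the compact open subgroups of $G$. Each meets $\Gamma$ in a finite set, so some compact open subgroup $U$ meets $\Gamma$ trivially. For nontrivial $K$, the $\Gamma$-system $K^{G/U}$ factors onto $K^\Gamma$ and is therefore free. Apply Proposition 2.3 with $V_1=V_2=K^{G/U}$, and vary $K$. □

**6. Bernoulli factors.** Assume again that $G^0$ is noncompact. Let $X\to Y$ be an ergodic extension of a free system. A *code over $Y$* is a site space $S$ over $Y$ together with invariant measurable labels $f(x,s)\in\mathbb N$, for $s\in S_y$ and $x$ above $y$. Its *cost* is $\langle H(f(\cdot,s)\mid y)\rangle$. Let $h(X\mid Y)$ be the infimum of the costs of codes which, together with $y$, determine $x$. The entropy in Theorem 1.3 is
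$$h(X):=\sup\{h(Y\times X\mid Y):Y\text{ is free and }Y\times X\text{ is ergodic}\}.$$

REMARK 6.1 (Rokhlin entropy). Let $Y_0$ be a cross section of density $\rho$, with preimage $X_0$. The orbit relation on $Y_0$ is generated by an action of a countable group. This action lifts to an aperiodic ergodic action on $X_0$ with the same stabilizers. Gathering labels at the points of the cross section shows that $h(X\mid Y)/\rho$ is the Rokhlin entropy of $X_0$ relative to $Y_0$. Here we use that a label of finite conditional entropy can be recoded, given $y$, to take countably many values. Two known theorems then read as follows.

1. (Subadditivity [3].) If $X\to X'\to Y$, then $h(X\mid Y)\le h(X\mid X')+h(X'\mid Y)$.
2. (Seward's relative factor theorem for aperiodic, not necessarily free, actions [19].) If $0<s\le h(X\mid Y)$, then $Y[s]$ is a factor of $X$ over $Y$.

Suppose $X_1$ is a free factor of $X$, the system $Y$ is free, and $Y\times X$ is ergodic. Suppose some code on $Y\times X$ over $Y$, of cost $c$, determines the point of $X_1$ together with $y$. Then
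$$h(Y\times X\mid Y)\le c+h(X\mid X_1).\tag{6.1}$$
Indeed, apply subadditivity to the factor generated by $y$ and the code. A code over $X_1$ pulls back to a code over this factor, with no increase in cost.

LEMMA 6.2 (Cheap free factors). *Let $X$ and $Y$ be free with $Y\times X$ ergodic, and let $\varepsilon>0$. Then $X$ has a free factor which is determined by $y$ and a code on $Y\times X$ over $Y$ of cost less than $\varepsilon$.*

PROOF. Fix $N$ as in Section 3. We first build a point process in $M$ which is a factor of $X$ and is cheap to encode. Let $m$ be a large integer, and set
$$m_n:=m^{2^n},\qquad F_n:=\bigcup_{j=1}^{m_n}u^jB(e,1/3),\qquad J_n:=F_{n+1}F_{n+1}^{-1},\qquad\eta_n:=m_n^{-4k-1}.$$
By Lemma 3.1, we have $\lambda(F_n)\ge m_n/C$, and right multiplication by any element of the symmetric set $J_n$ is $m_n^{4k}$-Lipschitz. Also, $J_n$ has an $\eta_n$-dense subset $I_n$ of size at most $m_n^C$. Right multiplication by $d_{n-1}\cdots d_0$, with $d_j\in I_j$, is $m_n^{4k}$-Lipschitz, since $m_0\cdots m_{n-1}\le m_n$.

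Apply Lemma 3.2 to $X$ with a fixed $\delta$, and let $\Sigma_{-1}$ be the set of centers. Inductively choose an equivariant maximal subset $\Sigma_n\subseteq\Sigma_{n-1}$ such that the sets $vF_n$, $v\in\Sigma_n$, are disjoint. Then $\Sigma_n$ has density at most $C/m_n$, and $\Sigma_0\cap L$ is infinite. By maximality, we may equivariantly assign to each $v\in\Sigma_n$ a parent $v^+\in\Sigma_{n+1}$ and a digit $d(v)\in I_n$ such that $\operatorname{dist}(v^+d(v),v)\le\eta_n$.

For $v_0\in\Sigma_0$ with ancestors $v_n$ and digits $d_n$, set
$$p(v_0):=\lim_nv_nd_{n-1}\cdots d_0.$$
Terms $n$ and $n+1$ are within $1/m_n$ of each other, so the limit exists and is within $2/m$ of $v_0$. For large $m$, the map $p$ is injective, and $\Sigma:=p(\Sigma_0)$ is locally finite and meets $L$ in an infinite set.

To encode $\Sigma$, take for each $n$ the cells of Lemma 3.2 over $Y$ with radius $\eta_n$. Label a cell by $d(v)$ if it contains a point $v\in\Sigma_n$, which is then unique. Leave the other cells blank. If $v\in Q$ and $v^+\in Q^+$, then $c(Q)d(v)^{-1}$ is within $3/m_n$ of $c(Q^+)$. The centers of nonblank cells of one level are $\delta/4$-separated, so for large $m$ this identifies $Q^+$. Starting from the cell of $v_0$, we thus find the cells $Q_n$ of all its ancestors, and then $p(v_0)=\lim_nc(Q_n)d_{n-1}\cdots d_0$.

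At level $n$, the cells have density $\sigma\le m_n^C$ and the nonblank cells have density $\rho\le C/m_n$. By concavity of entropy, this level costs at most
$$\rho\log(3\sigma/\rho)+\rho\log|I_n|\le C(\log m_n)/m_n.$$
So the total cost tends to $0$ as $m\to\infty$. This remains true if we also record one bit for each point of $\Sigma$.

Given a compact set $A\subset G$ and $\gamma>0$, we choose these bits as equivariant functions of $x$ so that, with probability at least $1-\gamma$, no element of $A\setminus N$ preserves the labeled set. Take an invariant map from the sites of $\Sigma$ to $[0,1]$ which is injective on fibers. Toss a fair coin for each dyadic interval of length $2^{-i}$, and give each site the coin of its interval. For fixed $x$, the bits of any finitely many sites are independent once $i$ is large. Elements of $A$ produce only finitely many points $v'$ in Remark 5.1. So the probability that some element of $A\setminus N$ preserves the labeled set tends to $0$ as $i\to\infty$. By dominated convergence and Fubini's theorem, some $i$ and some fixed outcome of the coins work.

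Carry this out for each $j\ge1$, with subgroups $N_j$ shrinking to $\{e\}$, compact sets $A_j$ increasing to $G$, error $\gamma=2^{-j}$, and cost less than $2^{-j}\varepsilon$. The labeled sets together generate a factor of $X$. By Borel–Cantelli, almost every stabilizer in this factor misses $A_j\setminus N_j$ for all large $j$, so it is trivial. □

PROOF OF THEOREM 1.3. Since $h(X)>0$, Lemma 6.2 and (6.1) give a free factor $X_1$ with $h(X\mid X_1)>0$. Fix $0<s<\min(t,h(X\mid X_1))$. By Remark 6.1(2), the system $X$ factors onto $X_1[s]\cong X_1\times\mathbb B_s$, and hence onto $\mathbb B_s$.

For every free $Y$ with $Y\times X$ ergodic, the isomorphism $Y\times\mathbb B_s\cong Y[s]$ gives a code of cost $s$ for this free factor. So (6.1) gives $h(X\mid\mathbb B_s)\ge h(X)-s\ge t-s$. By Remark 6.1(2) again, $X$ factors onto
$$\mathbb B_s[t-s]\cong\mathbb B_s\times\mathbb B_{t-s}\cong\mathbb B_t.$$
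The last assertion follows from Theorem 1.2(3). □

Theorem 1.2(1) shows that any Bernoulli system $V$ of entropy $t>0$ satisfies $V\times\mathbb B_\varepsilon\cong\mathbb B_{t+\varepsilon}$ for every $\varepsilon>0$. We do not know whether the extra factor can be removed when $V$ is free.

QUESTION 1. Is every free Bernoulli system of entropy $t>0$ isomorphic to $\mathbb B_t$?

## REFERENCES

[1] M. Abért and S. Mellick. Point processes, cost, and the growth of rank in locally compact groups. *Israel J. Math.* **251** (2022).

[2] M. Abért and B. Weiss. Bernoulli actions are weakly contained in any free action. *Ergodic Theory Dynam. Systems* **33** (2013).

[3] A. Alpeev and B. Seward. Krieger's finite generator theorem for actions of countable groups III. *Ergodic Theory Dynam. Systems* **41** (2021).

[4] L. Bowen. Measure conjugacy invariants for actions of countable sofic groups. *J. Amer. Math. Soc.* **23** (2010).

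[5] L. Bowen. Every countably infinite group is almost Ornstein. *Contemp. Math.* **567** (2012).

[6] L. Bowen. Locally compact sofic entropy theory. arXiv:2311.02425.

[7] L. Bowen, D. Hoff and A. Ioana. von Neumann's problem and extensions of non-amenable equivalence relations. *Groups Geom. Dyn.* **12** (2018).

[8] J. Feldman. $r$-entropy, equipartition, and Ornstein's isomorphism theorem in $\mathbb R^n$. *Israel J. Math.* **36** (1980).

[9] É. Janvresse, T. Meyerovitch, E. Roy and T. de la Rue. Poisson suspensions and entropy for infinite transformations. *Trans. Amer. Math. Soc.* **362** (2010).

[10] O. Kallenberg. Stability of critical cluster fields. *Math. Nachr.* **77** (1977).

[11] A. S. Kechris and B. D. Miller. *Topics in Orbit Equivalence.* Lecture Notes in Math. **1852**, Springer, 2004.

[12] A. S. Kechris, S. Solecki and S. Todorcevic. Borel chromatic numbers. *Adv. Math.* **141** (1999).

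[13] D. Kerr and H. Li. Bernoulli actions and infinite entropy. *Groups Geom. Dyn.* **5** (2011).

[14] D. Kyed, H. D. Petersen and S. Vaes. $L^2$-Betti numbers of locally compact groups and their cross section equivalence relations. *Trans. Amer. Math. Soc.* **367** (2015).

[15] Z. Liu. Poisson actions of noncompact locally compact sofic groups have completely positive sofic entropy. arXiv:2608.29599.

[16] D. Ornstein. Bernoulli shifts with the same entropy are isomorphic. *Adv. Math.* **4** (1970); Two Bernoulli shifts with infinite entropy are isomorphic. *Adv. Math.* **5** (1970).

[17] D. Ornstein. Imbedding Bernoulli shifts in flows. Lecture Notes in Math. **160**, Springer, 1970; The isomorphism theorem for Bernoulli flows. *Adv. Math.* **10** (1973).

[18] D. Ornstein and B. Weiss. Entropy and isomorphism theorems for actions of amenable groups. *J. Analyse Math.* **48** (1987).

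[19] B. Seward. Positive entropy actions of countable groups factor onto Bernoulli shifts. *J. Amer. Math. Soc.* **33** (2020).

[20] B. Seward. Bernoulli shifts with bases of equal entropy are isomorphic. *J. Mod. Dyn.* **18** (2022).

[21] B. Seward and R. Tucker-Drob. Borel structurability on the 2-shift of a countable group. *Ann. Pure Appl. Logic* **167** (2016).

[22] T. Tao. *Hilbert's Fifth Problem and Related Topics.* Amer. Math. Soc., 2014.

[23] A. Wilkens. Isomorphisms of Poisson systems over locally compact groups. *Ann. Probab.* **51** (2023).

[24] R. J. Zimmer. *Ergodic Theory and Semisimple Groups.* Birkhäuser, 1984.
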